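\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\de}{\partial}
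\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Vortex solitons for KGMP systems]{Orbitally stable vortices for Klein-Gordon-Maxwell-Proca systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q60, 35B35, 35J50, 37K45}
\keywords{Klein-Gordon-Maxwell-Proca system, vortex solutions, spinning Q-balls, solitons, orbital stability}

\begin{document}

\begin{abstract}
We prove that the three dimensional Klein-Gordon-Maxwell-Proca system has spinning solitons. For a class of Q-ball potentials containing the usual sextic one, and for an open set of small coupling constants and Proca masses, we find cylindrically symmetric vortices of any nonzero winding number and any large charge which are, up to symmetries, strict local minimizers of the energy at fixed charge. They are orbitally stable with respect to all finite energy perturbations, symmetric or not. Without the gauge field no vortex is such a local minimizer.
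\end{abstract}

\maketitle

\section{Introduction}

Gauge field theories have localized solutions which carry energy, charge and angular momentum. Such a solution can model a spinning particle only if it survives small perturbations. We study this question for a complex scalar field $\psi$ on $\R\times\R^3$ which interacts with a massive Abelian gauge field $(\phi,\bA)$. The Lagrangian density is
\[
\frac12\big[|D_t\psi|^2-|D\psi|^2\big]-W(|\psi|)
+\frac12\big[|\de_t\bA+\nabla\phi|^2-|\nabla\times\bA|^2\big]
+\frac{\mu^2}{2}\big[\phi^2-|\bA|^2\big],
\]
where $D_t=\de_t+iq\phi$, $D=\nabla-iq\bA$, $q>0$ is the coupling constant and $\mu>0$ is the Proca mass. It leads to the Klein-Gordon-Maxwell-Proca system
\begin{equation}\label{KGMP}
\begin{cases}
D_t^2\psi-D^2\psi+W'(|\psi|)\psi/|\psi|=0,\\
-\nabla\cdot(\de_t\bA+\nabla\phi)+\mu^2\phi=-q\im(\bar\psi D_t\psi),\\
\nabla\times\nabla\times\bA+\mu^2\bA+\de_t(\de_t\bA+\nabla\phi)=q\im(\bar\psi D\psi),
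\end{cases}
\end{equation}
which conserves the energy $\cE$ and the charge $\cC=-\int\im(\bar\psi D_t\psi)$.

Let $(r,\theta,x_3)$ be cylindrical coordinates. A \emph{vortex} of winding number $\ell\in\Z\setminus\{0\}$ is a nontrivial finite energy solution of the form
\[
\psi=u(r,x_3)e^{i(\ell\theta-\omega t)},\quad u\ge0,\qquad \phi=\phi(r,x_3),\qquad \bA=A(r,x_3)\,e_\theta .
\]
Its angular momentum is $\ell$ times its charge, and its profile solves
\begin{equation}\label{vortex}
\begin{cases}
-\Delta u+\big[|\ell\nabla\theta-q\bA|^2-(\omega-q\phi)^2\big]u+W'(u)=0,\\
-\Delta\phi+\mu^2\phi=q(\omega-q\phi)u^2,\\
\nabla\times\nabla\times\bA+\mu^2\bA=q(\ell\nabla\theta-q\bA)u^2,
\end{cases}
\qquad\text{in }\R^3 .
\end{equation}

In physics these solutions are known as spinning Q-balls, see \cite{C,VW,RV}. For $\mu=0$ their existence was proved by Benci and Fortunato \cite{BF09,BF10}. For arbitrary $\mu$, d'Avenia, Mederski and Pomponio \cite{DMP} found vortices of least action in the symmetric class, and proposed them as a first step towards \emph{solitons}, that is, stable solitary waves. All these constructions use the cylindrical symmetry and give no information on perturbations that break it.

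Stability is known for certain solitary waves without spin, see for instance \cite{BF12} for $\mu=0$ and small $q$. For vortices most of the evidence, which concerns equations without gauge field, points the other way. Bellazzini, Benci, Bonanno and Sinibaldi \cite{BBBS} showed that Klein-Gordon vortices are not global minimizers of the energy, even at fixed charge and angular momentum. They left local minimality and stability open, and their simulations indicate instability. For planar Schr\"odinger equations, vortices with a power nonlinearity and large $\ell$ are unstable \cite{Miz}. Some cubic-quintic vortices are numerically found to be spectrally stable \cite{PW}, but Cuccagna and Maeda \cite{CM} explained how such vortices can still be destroyed by radiation, because they have modes of negative energy. To our knowledge no vortex of \eqref{KGMP}, or of its limit cases $\mu=0$ and $q=0$, has been proved to be orbitally stable.

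In this paper we show that vortex solitons exist. We assume that
\begin{itemize}
\item[(W1)] $W\in C^\infty(\R)$ is even, $W(0)=0$, $W''(0)=m^2>0$ and $|W'''(s)|\le C(1+|s|^3)$;
\item[(W2)] there are $\omega_0\in(0,m)$ and $s_0>0$ such that $V(s):=W(s)-\frac12\omega_0^2s^2$ is positive on $(0,s_0)$ and $V(s_0)=V'(s_0)=0<V''(s_0)$.
\end{itemize}
Condition (W2) is a nondegenerate form of Coleman's condition \cite{C}. The model case is the positive potential $W(s)=\frac12m^2s^2-as^4+bs^6$, with $a,b>0$ and $a^2<2bm^2$. We set
\begin{equation}\label{Gamma}
\tau:=\int_0^{s_0}\sqrt{2V(s)}\,ds,\qquad \Gamma:=\frac{\omega_0^2s_0^4}{\tau}\,\frac{q^2}{\mu^3}.
\end{equation}

Let $\cX$ be the space of all finite energy states, described in Section \ref{se:vs}. Let $\cO\subset\cX$ be the orbit of a vortex under translations, rotations and constant changes of phase. We call the vortex \emph{orbitally stable} if for every $\eps>0$ there is $\delta>0$ such that, whenever $\dist(\bz_0,\cO)<\delta$,
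\begin{itemize}
\item[(a)] every solution with initial state $\bz_0$ which is continuous in $\cX$ and conserves $\cE$ and $\cC$ stays within distance $\eps$ of $\cO$ on its whole interval of existence;
\item[(b)] there is a weak solution with initial state $\bz_0$ which is defined for all $t\in\R$ and stays within distance $\eps$ of $\cO$.
\end{itemize}
With this definition no well-posedness assumption is needed. The main result reads as follows.

\begin{Th}\label{Th1}
There is a universal constant $\Gamma_*>4$ with the following property. Assume {\rm(W1)--(W2)} and let $\mathcal K\subset(4,\Gamma_*)$ be compact. Then there is $\mu_0>0$ such that, if $0<\mu<\mu_0$ and $\Gamma\in\mathcal K$, for every $\ell\in\Z\setminus\{0\}$ and every sufficiently large $\sigma$ the system \eqref{KGMP} has an orbitally stable vortex $\bz_*$ of winding number $\ell$ and charge $\sigma$. Moreover $0<\omega<m$, $u>0$ for $r>0$, and for some $c>0$
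\begin{equation}\label{lyap}
(\cE-\omega\cC)(\bz)-(\cE-\omega\cC)(\bz_*)\ge c\dist(\bz,\cO)^2\qquad\text{for all $\bz\in\cX$ near $\cO$.}
\end{equation}
\end{Th}

In particular $\bz_*$ is a local minimizer of the energy among all states of charge $\sigma$. These vortices are rings with radius of order $\sigma$ and almost fixed cross section. They come from a criterion in which neither (W2) nor any smallness of $q$ and $\mu$ is required. By a \emph{stable tube} we mean a straight cylindrical solution with zero action per unit length whose second variation is as positive as the symmetries allow (Definition \ref{def:tube}).

\begin{Th}\label{Th2}
Assume {\rm(W1)} and let $q,\mu>0$. If there is a stable tube, then for every $\ell\in\Z\setminus\{0\}$ and every sufficiently large $\sigma$ there is a vortex with all the properties listed in Theorem \ref{Th1}.
\end{Th}

The gauge field cannot be dispensed with in \eqref{lyap}.

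\begin{Prop}\label{Prop3}
Assume {\rm(W1)}. No vortex of the nonlinear Klein-Gordon equation $(q=0)$ with $0<\omega<m$ is a local minimizer of the energy at fixed charge.
\end{Prop}

\begin{Rem}
By rescaling the fields and space-time, Theorem \ref{Th1} gives vortex solitons for \emph{any} prescribed $q,\mu>0$ and a suitable sextic potential. On the other hand, we do not decide the stability of the ground states of \cite{DMP}, whose potentials are unbounded below and do not satisfy (W2). The case $\mu=0$ also remains open: there a charged tube has infinite energy per unit length.
\end{Rem}

Let us describe the proofs. A tube of Q-matter tends to break into droplets, like a liquid jet \cite{Ch}. We show in Section \ref{se:tube} that the Proca repulsion suppresses this instability when its range is comparable with the radius of the tube. The limit problem is the liquid drop model with Yukawa kernel. Bronsard, Merlet and Pegon \cite{BMP} observed that in screened liquid drop models cylinders can have less energy per unit volume than balls. For the Coulomb kernel, toroidal drops which are stable in a sense restricted to the axisymmetric class were found by Ren and Wei \cite{RW}.

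In Section \ref{se:ring} we bend the tube into a circle of radius $R$ and wind the phase $\ell$ times. The zero set of $\psi$ then lies where the field is very small, and the phase can unwind only if the ring is cut. The difficulty is that the second variation has eigenvalues of order $R^{-4}$, to which curvature, current and magnetic field all contribute. We do not compute them. We reduce the second variation to a $3\times3$ matrix depending on the wave number and on the curvature, and we show that the symmetries and the conservation of momentum force its minors to factorize. Their signs can then be read off from the straight tube.

Throughout, $c$ and $C$ stand for positive constants whose value may vary, and $\|\cdot\|_p$ is the norm of $L^p$.

\section{Variational setting}\label{se:vs}

In this section and in the next one we only assume (W1) and $q,\mu>0$.

\subsection{The energy space}
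Write $\bA=\ba+\nabla\chi$ with $\operatorname{div}\ba=0$, and put
\[
\Psi=e^{-iq\chi}\psi,\quad \Pi=e^{-iq\chi}D_t\psi,\quad \bb=\de_t\ba,\quad a_0=\phi+\de_t\chi,\quad \varrho=-\im(\Pi\bar\Psi).
\]
The second equation of \eqref{KGMP} becomes
\begin{equation}\label{gauss}
-\Delta a_0=q\varrho-\mu^2\phi,
\end{equation}
and we take this as the definition of $a_0$. Let $\mathbb P$ be the projection on divergence free fields and $D_\ba=\nabla-iq\ba$. Using the continuity equation for $\varrho$, system \eqref{KGMP} can be written as
\begin{equation}\label{ham}
\begin{aligned}
\de_t\Psi&=\Pi-iqa_0\Psi,&\qquad \de_t\Pi&=D_\ba^2\Psi-W'(|\Psi|)\Psi/|\Psi|-iqa_0\Pi,\\
\de_t\ba&=\bb,& \de_t\bb&=\Delta\ba-\mu^2\ba+q\,\mathbb P\im(\bar\Psi D_\ba\Psi),\\
\de_t\chi&=a_0-\phi,& \de_t\phi&=-\Delta\chi .
\end{aligned}
\end{equation}
A state is an element $\bz=(\Psi,\Pi,\ba,\bb,\chi,\phi)$ of the Hilbert space
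\[
\cX=H^1\times L^2\times\mathbb PH^1\times\mathbb PL^2\times\mathcal D^{1,2}\times\big(L^2\cap(\mathcal D^{1,2})'\big).
\]
Since $\varrho\in L^{6/5}$, we have $a_0\in\mathcal D^{1,2}$. The charge is $\cC=\int\varrho$ and the energy is
\[
\cE=\frac12\int\Big[|\Pi|^2+|D_\ba\Psi|^2+|\bb|^2+|\nabla\ba|^2+|\nabla a_0|^2+\mu^2\big(|\ba|^2+|\nabla\chi|^2+\phi^2\big)\Big]+\int W(|\Psi|).
\]
Both are of class $C^2$ on $\cX$, and \eqref{ham} is the Hamiltonian system of $\cE$ for the conjugate pairs $(\Psi,\Pi)$, $(\ba,\bb)$, $(\chi,-\mu^2\phi)$. A \emph{weak solution} is a weakly continuous curve in $\cX$ which solves \eqref{ham} in the sense of distributions.

\subsection{The static functional and its symmetries}
For $X=(\psi,\bA,\phi)\in H^1(\R^3,\C\times\R^3\times\R)=H^1(\R^3,\R^6)$ let $I(X)=\int\sL(X,\nabla X)$, where
\[
\sL=\frac12|\nabla\psi-iq\bA\psi|^2+W(|\psi|)+\frac12\big[|\nabla\bA|^2+\mu^2|\bA|^2\big]-\frac12\big[|\nabla\phi|^2+\mu^2\phi^2+(\omega-q\phi)^2|\psi|^2\big].
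\]
Here $\bA$ need not be divergence free. Apart from quadratic terms and the trilinear term $-q\bA\cdot\im(\bar\psi\nabla\psi)$, the density $\sL$ is a smooth function of $X$ with third derivatives bounded by $C(1+|X|^3)$. So $I$ is of class $C^2$ and, by the Sobolev inequality,
\begin{equation}\label{lip}
\|I''(X)-I''(X^0)\|\le C(\|X^0\|_\infty)\,\|X-X^0\|_{H^1}\qquad\text{if }\|X-X^0\|_{H^1}\le1 .
\end{equation}
By standard elliptic theory, if $|\omega|<m$ the critical points of $I$ are smooth and decay exponentially with their derivatives.

The functional $I$ is uniformly concave in $\phi$. Its maximum point $\phi_\psi$ depends smoothly on $\psi$, and we set $J(\psi,\bA)=I(\psi,\bA,\phi_\psi)$. We write variations as $\xi=(\zeta,\varphi)$, where $\varphi$ is the last component. For a quadratic form $Q$ which is negative definite in $\varphi$ we put
\[
\widehat Q(\zeta):=\max_\varphi Q(\zeta,\varphi).
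\]
At a critical point of $I$ we have $J''=\widehat{I''}$.

The functional $I$ is invariant under rigid motions and constant phases. It is also invariant under the \emph{parity} $X\mapsto(\psi,A_1,A_2,-A_3,\phi)(x_1,x_2,-x_3)$ and under $X\mapsto(\bar\psi,-A_1,A_2,-A_3,\phi)(x_1,-x_2,x_3)$. Hence
\[
H_\sharp:=\big\{(ue^{i\ell\theta},Ae_\theta,\phi)\in H^1:\ u,A,\phi\text{ are real functions of $(r,x_3)$, even in }x_3\big\}
\]
is the fixed space of a compact group of isometries preserving $I$. The critical points of $I|_{H_\sharp}$ are therefore critical points of $I$. They solve \eqref{vortex}, because $\operatorname{div}(Ae_\theta)=0$.

\subsection{From the second variation to stability}
Part (a) below is the classical Lyapunov argument, cf.\ \cite{GSS}.

\begin{Prop}\label{pr:stab}
Let $(\psi_*,\bA_*,\phi_*)\in H_\sharp$ be a nontrivial critical point of $I$, with $0<\omega<m$. Assume that $J''(\psi_*,\bA_*)\ge0$ on $H^1(\R^3,\R^5)$ and that its kernel is the tangent space to the orbit of $(\psi_*,\bA_*)$. Then the state $\bz_*=(\psi_*,-i(\omega-q\phi_*)\psi_*,\bA_*,0,0,\phi_*)$ satisfies \eqref{lyap} and is orbitally stable.
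\end{Prop}

\begin{proof}
The form $J''(\psi_*,\bA_*)$ is a compact perturbation of a coercive one, so it is coercive on the orthogonal complement of its kernel. A point near the orbit has a nearest point on it, and their difference is orthogonal to the tangent space. By Taylor's formula, $J-J(\psi_*,\bA_*)$ is thus bounded below, near the orbit, by $c$ times the squared $H^1$ distance to it. Expanding the squares and using \eqref{gauss} we find
\begin{multline*}
\cE-\omega\cC=J(\Psi,\ba)+\frac12\|\Pi+i(\omega-q\phi_\Psi)\Psi\|_2^2+\frac12\|\nabla(a_0-\phi_\Psi)\|_2^2\\
+\frac{\mu^2}2\|\phi-\phi_\Psi\|_2^2+\frac12\|\bb\|_2^2+\frac{\mu^2}2\|\nabla\chi\|_2^2 .
\end{multline*}
The map $\Psi\mapsto\phi_\Psi$ is locally Lipschitz, and \eqref{gauss} controls $\phi$ in $(\mathcal D^{1,2})'$ in terms of $a_0$, $\Psi$ and $\Pi$. This gives \eqref{lyap}. Consequently, for small $\eps$, any continuous curve in $\cX$ which starts close enough to $\cO$ and conserves $\cE-\omega\cC$ remains within distance $\eps$ of $\cO$. In particular (a) holds.

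To prove (b), let $\mathsf P_n$ be the Fourier projection on the frequencies of modulus in $[1/n,n]$. On $\mathsf P_n\cX$ consider \eqref{ham} with $\mathsf P_n$ applied to the right hand side, and with initial state $\mathsf P_n\bz_0\to\bz_0$. This is an ordinary differential equation, Lipschitz on bounded sets. It is the Hamiltonian system of $\cE|_{\mathsf P_n\cX}$ and it is phase invariant, so it conserves $\cE$ and $\cC$. Hence, for large $n$, its solution $\bz_n$ stays within distance $\eps$ of $\cO$, and so it is global and bounded.

The derivatives $\de_t\bz_n$ are bounded in $H^{-1}+L^6$. So, along a subsequence, $\bz_n(t)\rightharpoonup\bz(t)$ for every $t$, with $\bz$ weakly continuous. By Rellich's theorem the right hand side of \eqref{ham} is weakly sequentially continuous from $\cX$ to $H^{-1}+L^6$. By dominated convergence $\bz$ is a weak solution.

Finally, choose symmetries $g_n(t)$ with $\|\bz_n(t)-g_n(t)\bz_*\|\le\eps$. Since $\|\de_t\Psi_n\|_2\le C$, for $|t-s|\le\eps$ we have $\|g_n(t)\psi_*-g_n(s)\psi_*\|_2\le C\eps<\|\psi_*\|_2$. This bounds the difference of the corresponding translations. So for fixed $t$ the sequence $g_n(t)$ is relatively compact, and $\dist(\bz(t),\cO)\le\eps$ by weak lower semicontinuity.
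\end{proof}

\subsection{Straight tubes}
Solutions with $\bA=0$ and real profile which do not depend on $x_2$ satisfy, in the plane of the variable $y=(y_1,y_3)$,
\begin{equation}\label{tube}
-\Delta U+W'(U)=\Omega^2U,\qquad -\Delta\Phi+\mu^2\Phi=q\Omega U^2,\qquad \Omega:=\omega_*-q\Phi .
\end{equation}
Their action per unit length is
\[
T=\int_{\R^2}\Big[\frac12|\nabla U|^2+W(U)-\frac12\Omega^2U^2-\frac12|\nabla\Phi|^2-\frac{\mu^2}2\Phi^2\Big].
\]
After maximizing in $\varphi$, the second variation for a perturbation $e^{ikx_2}v(y)$ of the amplitude is given by the following operator in $L^2(\R^2)$:
\[
L(k)=-\Delta+k^2+W''(U)-\Omega^2+4q^2\,\Omega U\big(-\Delta+k^2+\mu^2+q^2U^2\big)^{-1}\Omega U .
\]

\begin{Def}\label{def:tube}
A \emph{stable tube} is a radial solution $(U,\Phi)$ of \eqref{tube} in the Schwartz class, with $U>0$ and $0<\omega_*<m$, such that
\begin{itemize}
\item[(T1)] $T=0$;
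\item[(T2)] $L(k)\ge c\min\{k^4,1\}$ for all $k\in\R$, and $\ker L(0)=\operatorname{span}\{\de_1U,\de_3U\}$.
\end{itemize}
\end{Def}

Since $(-\Delta+\mu^2+q^2U^2)\Phi=q\omega_*U^2$, we have $\Phi>0$ and
\begin{equation}\label{chargetube}
q\int_{\R^2}\Omega U^2=\mu^2\int_{\R^2}\Phi>0 .
\end{equation}

\section{Bending a tube into a ring}\label{se:ring}

In this section we prove Theorem \ref{Th2}. We fix a stable tube and $\ell\ne0$; constants may depend on both.

\subsection{Fourier decomposition}
We regard $X$ as an $\R^6$-valued field, and from now on in this section $i$ is the imaginary unit of the complexification $\C^6$. Put
\[
\sS X=(-\ell X_2,\ell X_1,-X_4,X_3,0,0),\qquad \kappa=\frac1R,\qquad y=(r-R,x_3),\qquad h=\frac rR=1+\kappa y_1 .
\]
The elements of $H_\sharp$ have the form $X=e^{\theta\sS}Y(y)$, where $Y$ is \emph{symmetric}: it is even in $y_3$ and its second, third and fifth components vanish. On the half plane $\{\theta=0\}$ we have $X=Y$ and $\de_2X=\kappa h^{-1}\sS Y$. By rotation invariance,
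\[
I(X)=2\pi R\int\mathfrak l\,dy,\qquad \mathfrak l:=h\,\sL\big(Y,\de_1Y,\kappa h^{-1}\sS Y,\de_3Y\big).
\]
Let $\cF(Y,\omega,\kappa)$ be the Euler-Lagrange expression of $\int\mathfrak l\,dy$ with respect to $\langle\xi,\xi'\rangle=\int\xi\cdot\bar\xi'\,dy$.

The complexified space $H^1$ and the Hermitian form $I''(X)$ split into the orthogonal \emph{sectors} of the fields $e^{ij\theta}e^{\theta\sS}\xi(y)$, $j\in\Z$. On sector $j$ the form equals $2\pi R\,Q_{k,\kappa}(\xi)$, where $k=j\kappa$ and
\begin{equation}\label{Q}
Q_{k,\kappa}(\xi)=\int\sL''\big[\mathbf j\xi,\overline{\mathbf j\xi}\,\big]\,h\,dy=:\langle H(k,\kappa)\xi,\xi\rangle,\qquad
\mathbf j\xi=\big(\xi,\de_1\xi,h^{-1}(ik+\kappa\sS)\xi,\de_3\xi\big).
\end{equation}
This formula makes sense for all real $k$, and $\overline{H(k,\kappa)}=H(-k,\kappa)$.

For $\kappa=0$ we take $\omega=\omega_*$ and $Y=Y_0:=(U,0,0,0,0,\Phi)$. Then the first and the last component decouple from the others. Write $\zeta=(v,w,\ba)\in\C\times\C\times\C^3$ and $\nabla_k=(\de_1,ik,\de_3)$. Using the equation of $U$ we get
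\begin{equation}\label{Q0}
\widehat Q_{k,0}(\zeta)=\langle L(k)v,v\rangle+\int\Big[U^2\big|\nabla_k(w/U)-q\ba\big|^2+|\nabla_k\ba|^2+\mu^2|\ba|^2\Big]dy .
\end{equation}
The integrand is at least $|ikw-qUa_2|^2+\mu^2|\ba|^2$. So $\widehat Q_{k,0}$ is positive definite for $k\ne0$, and
\begin{equation}\label{Q0low}
\widehat Q_{k,0}(\zeta)\ge c\big(k^4\|v\|_2^2+k^2\|w\|_2^2\big)\qquad\text{for }|k|\le1 .
\end{equation}
Moreover, by \eqref{Q0} and (T2), the kernel of $H_0:=H(0,0)$ is spanned by
\[
Z_1=\de_1Y_0,\qquad Z_2=(0,U,0,0,0,0),\qquad Z_3=\de_3Y_0 .
\]
Let $N_a$ be obtained from $Z_a$ by replacing the last component with $0$, multiplying by a radial cut-off function and normalizing, so that $\langle Z_a,N_b\rangle=\delta_{ab}$. With respect to parity, $N_1$ and $N_2$ are even and $N_3$ is odd.

The operator $H_0$ is self-adjoint. It differs from a constant coefficient operator which is invertible on the Schwartz class $\cS$ by lower order terms with coefficients in $\cS$. By the Fredholm alternative, for all $f\in\cS$ and $\mathbf c\in\C^3$ there is a unique $(\xi,\beta)\in\cS\times\C^3$ with
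\begin{equation}\label{fred}
H_0\xi=f+\sum_b\beta_bN_b,\qquad \langle\xi,N_b\rangle=c_b\quad(b=1,2,3).
\end{equation}
If $f$ is real and symmetric and $\mathbf c=0$, then so is $\xi$, and $\beta_2=\beta_3=0$.

\subsection{A formal solution}
We work with formal power series whose coefficients are numbers or elements of $\cS$. We expand $h^{-1}=\sum(-\kappa y_1)^n$, and we expand $\sL$ by Taylor's formula at $Y_0$.

\begin{Lem}\label{le:formal}
There are series $Y(\kappa)=Y_0+\kappa Y_1+\cdots$, with real symmetric coefficients, and $\omega(\kappa)=\omega_*+\kappa\omega_1+\cdots$ such that $\cF(Y(\kappa),\omega(\kappa),\kappa)=0$.
\end{Lem}

\begin{proof}
Applying \eqref{fred} degree by degree, we find a symmetric series $Y=Y_0+\cdots$ and a scalar series $\beta$, in the two variables $\kappa$ and $\omega-\omega_*$, such that $\cF(Y,\omega,\kappa)=\beta N_1$. The density $\mathfrak l$ depends explicitly on $y_1$ only through $h$. Integrating its total derivative in $y_1$ gives
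\[
\beta\,\langle N_1,\de_1Y\rangle=\langle\cF,\de_1Y\rangle=-\kappa\,\mathcal T,\qquad \mathcal T(\omega,\kappa):=\int\de_h\mathfrak l\,dy .
\]
For $\kappa=0$ we have $\mathcal T=\int\sL\,dy$. So the constant term of $\mathcal T$ is $T=0$. Since $Y_0$ is a critical point, the coefficient of $\omega-\omega_*$ is $-\int\Omega U^2$, which is not zero by \eqref{chargetube}. Hence $\mathcal T(\omega,\kappa)=0$ has a formal solution $\omega(\kappa)$. As $\langle N_1,\de_1Y\rangle=1+\cdots$ is invertible, $\beta(\omega(\kappa),\kappa)=0$.
\end{proof}

We will use two consequences of the invariance of $\sL$: an infinitesimal symmetry applied to a solution solves the linearized equation, and
\begin{equation}\label{noether}
\sum_{a=1}^3\de_a(P^a\cdot\de_1X)=\de_1\sL,\qquad P^a:=\frac{\de\sL}{\de(\de_aX)} .
\end{equation}
For an arbitrary smooth field $X=e^{\theta\sS}Y$ both statements hold on $\{\theta=0\}$ up to remainders which are linear in $\cF$ and its derivatives. Therefore they hold for the formal solution as identities between series.

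\subsection{The soft modes}
We insert $Y(\kappa)$ and $\omega(\kappa)$ in \eqref{Q}, so that $H$ becomes a series in $(k,\kappa)$. By \eqref{fred} there are unique series $\Xi_a=Z_a+\cdots$ and $M_{ba}$ in $(k,\kappa)$ with
\begin{equation}\label{Xi}
H\,\Xi_a=\sum_bM_{ba}N_b,\qquad \langle\Xi_a,N_b\rangle=\delta_{ab}.
\end{equation}
Since $\langle\de_k\Xi_a,N_b\rangle=0$, we have
\begin{equation}\label{dM}
M_{ba}=\langle H\Xi_a,\Xi_b\rangle,\qquad \de_kM_{ba}=\langle(\de_kH)\Xi_a,\Xi_b\rangle .
\end{equation}
Thus $M$ is Hermitian, $\overline{M(k,\kappa)}=M(-k,\kappa)$, and $M_{13}=M_{23}=0$ by parity. The diagonal entries and $|M_{12}|^2$ are real and even in $k$. The next lemma is the core of the proof.

\begin{Lem}\label{le:factor}
There are real series $E_1,E_2,E_3$ in $(k,\kappa)$, with positive constant terms, such that
\[
M_{11}M_{22}-|M_{12}|^2=k^2(k^2-\kappa^2)^2E_1,\qquad M_{22}=k^2E_2,\qquad M_{33}=k^2(k^2-\kappa^2)E_3 .
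\]
Moreover the first nonzero term of $M_{11}(0,\kappa)$ has degree at most $4$ and a positive coefficient.
\end{Lem}

\begin{proof}
\emph{Step 1: zeros due to the symmetries.} Let $k=0$ or $k=\kappa$, let $\xi$ be a series in $\kappa$ with $H(k,\kappa)\xi=0$, and put $c_a=\langle\xi,N_a\rangle$. The uniqueness in \eqref{fred} gives $\xi=\sum c_a\Xi_a$ and $M(k,\kappa)\mathbf c=0$.

The generator of the phase belongs to $k=0$ and has only its second component different from zero, so $\mathbf c=(0,1+\cdots,0)$. Hence $M_{12}$ and $M_{22}$ vanish at $k=0$. The translation along $e_3$ belongs to $k=0$ and has $c_3=1+\cdots$. Hence $M_{33}$ vanishes at $k=0$ too.

Let $e=e_1+ie_2=e^{i\theta}(e_r+ie_\theta)$. The translation along $e$ and the rotation about $e$ belong to the sector $j=1$, that is to $k=\kappa$. After multiplying the second one by $i\kappa$, they give
\[
\xi_+=\de_1Y+i\kappa h^{-1}\sS Y,\qquad \xi_-=h\,\de_3Y-\kappa y_3\,\xi_+-i\kappa\,(0,0,e\times\bA,0).
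\]
As $\xi_-=Z_3+\cdots$, the entry $M_{33}$ vanishes at $k=\kappa$. Since $M_{22}$ and $M_{33}$ are even in $k$, they factorize as claimed. Also $M_{12}=kE_0$ for some series $E_0$.

\emph{Step 2: a double zero due to the conservation of momentum.} Let $\mathbf c=(c_1,c_2,0)$, with $c_1=1+\cdots$, be the vector associated with $\xi_+$, so that $M(\kappa,\kappa)\mathbf c=0$. For $k=\kappa$, $\mathbf j\xi_+$ consists of the value and the gradient of $(\de_1+i\de_2)X$ on $\{\theta=0\}$. By \eqref{Q}, \eqref{dM} and the chain rule,
\[
\mathbf c^*\de_kM(\kappa,\kappa)\,\mathbf c
=2\re\int(\de_1+i\de_2)P^2\cdot\overline{i(\de_1+i\de_2)X}\,dy
=2\int\big(\de_2P^2\cdot\de_1X-\de_1P^2\cdot\de_2X\big)dy .
\]
The last integrand is $\de_2(P^2\cdot\de_1X)-\de_1(P^2\cdot\de_2X)$. By \eqref{noether} it equals
\[
\de_1\big(\sL-P^1\cdot\de_1X-P^2\cdot\de_2X\big)-\de_3\big(P^3\cdot\de_1X\big),
\]
so the integral is zero. Thus $\mathbf c^*M(k,\kappa)\mathbf c$ is divisible by $(k-\kappa)^2$, while $M(k,\kappa)\mathbf c$ is divisible by $k-\kappa$. The identity
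\[
|c_1|^2\big(M_{11}M_{22}-|M_{12}|^2\big)=(\mathbf c^*M\mathbf c)\,M_{22}-|(M\mathbf c)_2|^2
\]
shows that $M_{11}M_{22}-|M_{12}|^2$ is divisible by $(k-\kappa)^2$. It is divisible by $(k+\kappa)^2$ because it is even in $k$, and by $k^2$ by Step 1. Unique factorization in $\R[[k,\kappa]]$ gives the first formula, which we can also write as
\begin{equation}\label{M11}
M_{11}E_2=|E_0|^2+(k^2-\kappa^2)^2E_1 .
\end{equation}

\emph{Step 3: signs.} Let $\kappa=0$. Then $M_{12}=0$, by the decoupling noted before \eqref{Q0}. Let $(\zeta_a,\varphi_a)$ be a truncation of $\Xi_a(k,0)$ of high degree. The last component of $H\Xi_a$ is zero, so $\varphi_a$ is the maximizer in the definition of $\widehat Q_{k,0}(\zeta_a)$ up to a high power of $k$. Hence $\widehat Q_{k,0}(\zeta_a)$ agrees with $M_{aa}(k,0)$ to high order. By \eqref{Q0low} it is at least $ck^2$ for $a=2$, and at least $ck^4$ for $a=1,3$, when $k$ is small. This gives $E_2(0,0)>0$, $E_3(0,0)>0$ and, by \eqref{M11}, $E_1(0,0)>0$. The last assertion follows from \eqref{M11} with $k=0$.
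\end{proof}

\subsection{The true solution and its second variation}
We now truncate all series at total degree $12$, keeping the same symbols. Let $\eta$ be a radial cut-off function, equal to $1$ for $|y|\le1/4$ and to $0$ for $|y|\ge1/2$. For large $R$ we take $\omega=\omega(\kappa)\in(0,m)$ and set
\[
X^0_R=e^{\theta\sS}\,\eta(\kappa y)\,Y(\kappa)\in H_\sharp .
\]
This field is bounded in $W^{1,\infty}$ uniformly in $R$. Since the coefficients are Schwartz functions and $1/2\le h\le3/2$ on the support, Lemma \ref{le:formal} gives
\begin{equation}\label{err}
\|I'(X^0_R)\|_{H^{-1}}\le CR^{1/2}\kappa^{13}.
\end{equation}

In the next two lemmas $X$ is any element of $H_\sharp$ with $\|X-X_R^0\|_{H^1}\le\kappa^8$, and $Q_j$ is the form \eqref{Q} at $X$ with $k=j\kappa$. We denote by $\|\cdot\|_j$ the $H^1(\R^3)$ norm on sector $j$, divided by $\sqrt{2\pi R}$. Let $\cH_j$ be the corresponding space of the $\zeta$'s, and let $\cH_j^\perp$ be the subspace where $\langle\zeta,N_b\rangle=0$ for $b=1,2,3$. The forms $Q_j$ are uniformly bounded, and uniformly negative definite in $\varphi$. By \eqref{lip}, replacing $X$ with $X_R^0$ changes $Q_j$ and $\widehat Q_j$ by $O(\kappa^8)$ in norm.

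\begin{Lem}\label{le:coer}
There is $c>0$ such that, for large $R$, $\widehat Q_j\ge c\|\cdot\|_j^2$ on $\cH_j^\perp$ for all $j$. Given $\delta>0$, for large $R$ the form $\widehat Q_j$ is positive definite on $\cH_j$ for all $j$ with $|j|\kappa\ge\delta$.
\end{Lem}

\begin{proof}
If one of the assertions fails, there are $R_n\to\infty$, $j_n$ and $\zeta_n$ with $\|\zeta_n\|_{j_n}=1$ and $\limsup\widehat Q_{j_n}(\zeta_n)\le0$, such that either $\zeta_n\in\cH_{j_n}^\perp$ for all $n$, or $|k_n|\ge\delta$ for all $n$, where $k_n=j_n/R_n$. We may assume that $X=X_{R_n}^0$, and that $\zeta_n$ converges to some $\zeta\in H^1(\R^2)$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$.

The form $Q_{j_n}(\cdot,0)$ is the sum of two parts. The first is the second variation at $X=0$, which is uniformly coercive because $\omega_*<m$. The second contains at most one derivative, and its coefficients tend to zero as $|y|\to\infty$ uniformly in $n$. If $\zeta=0$, the second part tends to zero along $\zeta_n$, which contradicts $Q_{j_n}(\zeta_n,0)\le\widehat Q_{j_n}(\zeta_n)$.

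So $\zeta\ne0$. Since $\|\zeta_n\|_{j_n}=1$, the sequence $k_n$ is then bounded, and we may assume $k_n\to k$. By lower semicontinuity of the first part and convergence of the remaining terms, for all $\varphi\in C_0^\infty(\R^2)$
\[
Q_{k,0}(\zeta,\varphi)\le\liminf_n Q_{j_n}(\zeta_n,\varphi)\le0 .
\]
Hence $\widehat Q_{k,0}(\zeta)\le0$. By \eqref{Q0}, $k=0$ and $\zeta$ consists of the first five components of a nonzero element of $\ker H_0$. This contradicts both alternatives.
\end{proof}

\begin{Lem}\label{le:matrix}
There is $\delta>0$ such that, for large $R$ and $|j|\kappa\le\delta$, there are uniformly bounded $\tilde\zeta_1,\tilde\zeta_2,\tilde\zeta_3\in\cH_j$ with $\langle\tilde\zeta_a,N_b\rangle=\delta_{ab}$ and a Hermitian matrix $\widetilde M$ such that
\begin{equation}\label{split}
\widehat Q_j\Big(\sum_ac_a\tilde\zeta_a+\zeta^\perp\Big)=\mathbf c^*\widetilde M\mathbf c+\widehat Q_j(\zeta^\perp)\qquad\text{for all }\mathbf c\in\C^3,\ \zeta^\perp\in\cH_j^\perp .
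\end{equation}
Moreover $\widetilde M>0$ if $|j|\ge2$, $\widetilde M_{22}>0$ if $|j|=1$, and $\widetilde M_{11}\ge c\kappa^4$ if $j=0$.
\end{Lem}

\begin{proof}
Let $k=j\kappa$ with $|k|\le1$, let $\eps=|k|+\kappa$, and write $\eta(\kappa y)\Xi_a=(\zeta_a,\varphi_a)$. We use the same letter for a form and for its polarization. By \eqref{Xi}, for all $\xi$ in sector $j$,
\[
Q_j\big((\zeta_a,\varphi_a),\xi\big)=\sum_bM_{ba}\langle N_b,\xi\rangle+O(\eps^8)\|\xi\|_j .
\]
Take $\xi=(\zeta,\varphi)$, where $\varphi$ is the maximizer associated with $\zeta$. Then $\|\xi\|_j\le C\|\zeta\|_j$, and the left hand side does not depend on $\varphi_a$ and equals $\widehat Q_j(\zeta_a,\zeta)$. As the last component of $N_b$ is zero,
\[
\widehat Q_j(\zeta_a,\zeta)=\sum_bM_{ba}\langle N_b,\zeta\rangle+O(\eps^8)\|\zeta\|_j .
\]
By Lemma \ref{le:coer} we can add to $\zeta_a$ an element of $\cH_j^\perp$ of norm $O(\eps^8)$ so that the sum $\tilde\zeta_a$ is $\widehat Q_j$-orthogonal to $\cH_j^\perp$. This gives \eqref{split} with $\widetilde M=M+O(\eps^8)$, and $\widetilde M_{13}=\widetilde M_{23}=0$ by parity. By Lemma \ref{le:factor},
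\begin{gather*}
\widetilde M_{22}=E_2(0,0)k^2+O(\eps^3),\qquad \widetilde M_{33}=E_3(0,0)k^2(k^2-\kappa^2)+O(\eps^5),\\
\widetilde M_{11}\widetilde M_{22}-|\widetilde M_{12}|^2=E_1(0,0)k^2(k^2-\kappa^2)^2+O(\eps^7).
\end{gather*}
If $j\ne0$ then $\eps\le2|k|$, and if $|j|\ge2$ then $k^2-\kappa^2\ge\frac34k^2$. This proves the claims for $j\ne0$, when $\delta$ is small. The claim for $j=0$ follows from the last assertion of Lemma \ref{le:factor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
As a first step we find an exact solution. Variations in $H_\sharp$ belong to sector $0$ and are orthogonal to $N_2$ and $N_3$. By Lemmas \ref{le:coer} and \ref{le:matrix}, $\widehat Q_0\ge c\kappa^4\|\cdot\|_0^2$ on them. Since $I''$ is uniformly negative definite in $\varphi$, eliminating $\varphi$ shows that $I''(X_R^0):H_\sharp\to H_\sharp'$ has an inverse of norm at most $C\kappa^{-4}$. By \eqref{lip} and \eqref{err}, for large $R$ the map
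\[
X\mapsto X-I''(X_R^0)^{-1}I'(X)
\]
is a contraction of the closed ball of $H_\sharp$ with center $X^0_R$ and radius $\kappa^8$. Its fixed point $X_R=(ue^{i\ell\theta},Ae_\theta,\phi)$ is a critical point of $I$ and depends continuously on $R$. Its charge is $2\pi R\big(\int\Omega U^2+o(1)\big)$. By \eqref{chargetube} it takes all sufficiently large values.

As a second step we study $J''$ at $X_R$. By Lemmas \ref{le:coer} and \ref{le:matrix} it is positive definite on each sector with $|j|\ge2$. In each of the sectors $j=0,\pm1$, the symmetries used in Step 1 of Lemma \ref{le:factor}, or their conjugates, give two elements of the kernel. These are nonzero: for the rotations, note that $|\psi|$ vanishes on the axis and so is not radial. They are independent because they have opposite parities. By \eqref{split}, $\widetilde M$ has rank at most one in these sectors. It also has a positive diagonal entry, so it is nonnegative and of rank one. Therefore $J''\ge0$, and its kernel is the six dimensional tangent space to the orbit.

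Finally, consider variations in sector $0$ of the form $\zeta=(0,w,0,0,0)$ with $w$ real. On them $\widehat Q_0$ is the form of a scalar Schr\"odinger operator. It vanishes at $w=u$, hence at $w=|u|$. By the description of the kernel, $|u|$ is a multiple of $u$. Since $X_R$ is close to $X_R^0$ we get $u\ge0$, and $u>0$ for $r>0$ by the strong maximum principle. Proposition \ref{pr:stab} completes the proof.
\end{proof}

\section{A thin-wall approach to stable tubes}\label{se:tube}

In this section we assume (W1)--(W2) and we construct stable tubes.

\subsection{The limit problem}
Let $\rI_n,\rK_n$ be the modified Bessel functions; for the formulas used below see \cite[Chapter 10]{DLMF}. The Green function of $-\de_x^2-x^{-1}\de_x+n^2x^{-2}+s$ in $L^2((0,\infty),x\,dx)$ is
\[
G_{n,s}(x,x')=\rI_n\big(\sqrt s\min\{x,x'\}\big)\,\rK_n\big(\sqrt s\max\{x,x'\}\big).
\]
By the maximum principle it is decreasing in $n$ and $s$. We have $G_{n,s}(1,1)=p(n^2,s)$, where
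\[
\frac1{p(t,s)}:=\inf\Big\{\int_0^\infty\Big[f'^2+\Big(\frac t{x^2}+s\Big)f^2\Big]x\,dx:\ f(1)=1\Big\},\qquad t\ge0,\ s>0 .
\]
Thus $1/p$ is concave, and $p$ is convex, strictly so in $s$. For $\nu>0$ we put
\[
p_n=p(n^2,\nu^2)=\rI_n(\nu)\rK_n(\nu),\qquad d_n=-\de_sp(n^2,\nu^2)=\int_0^\infty G_{n,\nu^2}(1,x)^2\,x\,dx,
\]
so that $d_0>d_1>d_2>\dots>0$, and $D=p_0-p_1-d_1$. The recurrence relations give
\begin{equation}\label{rec}
4d_1=p_0-p_2,\qquad \frac{d}{d\nu}(\nu^3d_1)=\nu^2D .
\end{equation}
By the addition theorem $p_n=\frac1\pi\int_0^\pi\rK_0(2\nu\sin\frac\alpha2)\cos n\alpha\,d\alpha$. Hence
\begin{equation}\label{D}
D=\frac{3p_0-4p_1+p_2}4=\frac1{2\pi}\int_0^\pi\rK_0\Big(2\nu\sin\frac\alpha2\Big)(1-\cos\alpha)^2\,d\alpha>0 .
\end{equation}
In these integrals and in their derivatives with respect to $\nu$, substitute $t=2\nu\sin\frac\alpha2$. The integrals over $(0,\infty)$ of $\rK_0$, $t\rK_1$, $t^3\rK_1$, $t^4\rK_0$ are $\frac\pi2$, $\frac\pi2$, $\frac{3\pi}2$, $\frac{9\pi}2$. So, as $\nu\to\infty$,
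\begin{equation}\label{asy}
p_0\sim\frac1{2\nu},\qquad d_0\sim\frac1{4\nu^3},\qquad d_0-d_1\sim\frac3{8\nu^5},\qquad D\sim\frac9{16\nu^5}.
\end{equation}
The limit of the second variation will be given by the numbers
\[
\Lambda_n(k)=n^2-1+k^2+\frac{p(n^2,\nu^2+k^2)-p_1}{d_1},\qquad n=0,1,2,\dots,\quad k\ge0 .
\]
The part $n^2-1+k^2$ comes from surface tension. It is negative for $n=0$ and $k<1$, which is the Rayleigh-Plateau instability.

\begin{Lem}\label{le:bessel}
There is $\nu_*>0$ such that, if $\nu>\nu_*$, then $\Lambda_n(k)>0$ for all $(n,k)\ne(1,0)$.
\end{Lem}

\begin{proof}
As a function of $k^2$, $\Lambda_n$ is strictly convex with slope $1-d_n/d_1$ at $0$. So it is strictly increasing for $n\ge1$. As $\Lambda_1(0)=0$, this settles $n=1$. By \eqref{rec} and \eqref{D}, $\Lambda_2(0)=D/d_1>0$. Convexity in $n^2$ then gives $\Lambda_n(0)>0$ for all $n\ge2$.

For $n=0$, put $z=p_0+k^2d_0$ and $\beta=\sqrt{d_1/d_0}$. The concavity of $1/p$ gives $p(0,\nu^2+k^2)\ge p_0^2/z$. Therefore
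\[
d_1\Lambda_0(k)\ge\beta^2(z-p_0)+\frac{p_0^2}z-p_1-d_1\ge(2\beta-\beta^2)p_0-p_1-d_1=D-(1-\beta)^2p_0 .
\]
By \eqref{asy}, $1-\beta\sim3/(4\nu^2)$, and the right hand side is asymptotic to $9/(32\nu^5)>0$.
\end{proof}

By \eqref{rec}--\eqref{asy} the function $1/(\nu^3d_1)$ is strictly decreasing and tends to $4$. We define $\Gamma_*$ as its value at $\nu_*$.

In the rest of the section we consider a sequence of parameters $(q,\mu)$ such that
\begin{equation}\label{regime}
\mu\to0,\qquad \Gamma\to\bar\Gamma\in(4,\Gamma_*).
\end{equation}
In particular $q^2=O(\mu^3)$. Let $\bar\nu>\nu_*$ be the solution of $\bar\Gamma\nu^3d_1=1$, and set
\[
F(\nu,\lambda)=\frac{\nu^2}2\big(e(\nu)-\lambda\big),\qquad e(\nu)=\frac2\nu+\bar\Gamma\Big(\frac12-p_1\Big),\qquad \bar\lambda=e(\bar\nu).
\]
We have $e'(\nu)=2\nu^{-2}(\bar\Gamma\nu^3d_1-1)$, so $e'(\bar\nu)=0<e''(\bar\nu)$. Hence $(\bar\nu,\bar\lambda)$ is a nondegenerate zero of the map $(F,\de_\nu F)$. The Wronskian identity $\rI_0\rK_1+\rI_1\rK_0=1/\nu$ also gives
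\begin{equation}\label{Fnu}
\de_\nu F=1-\lambda\nu+\bar\Gamma\nu^2\,\rI_1(\nu)\rK_0(\nu).
\end{equation}

\subsection{A tube with zero action}
Let $\Theta$ be a decreasing solution of $\Theta''=V'(\Theta)$ with $\Theta(-\infty)=s_0$ and $\Theta(+\infty)=0$. It reaches its limits exponentially fast, and $\int\Theta'^2=\tau$. The operator $-\de^2+V''(\Theta)$ on $\R$ is nonnegative, and its bounded null solutions are the multiples of $\Theta'<0$. From now on $r=|y|$.

\begin{Lem}\label{le:tube}
For small $\mu$ in \eqref{regime}, there are $\omega_*=\omega_0+O(\mu)$, $\rho=(\bar\nu+o(1))/\mu$ and a radial Schwartz solution of \eqref{tube} with $U>0$, $T=0$, $\|q\Phi\|_\infty=O(\mu)$, and
\begin{equation}\label{Uest}
\begin{gathered}
|U-\Theta(r-\rho)|+|U'-\Theta'(r-\rho)|\le C\mu\quad\text{for }r\ge0,\\
|U|+|U'|\le Ce^{-c(r-\rho)}\quad\text{for }r\ge\rho .
\end{gathered}
\end{equation}
\end{Lem}

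\begin{proof}
We use a Lyapunov-Schmidt reduction. Let $(\nu,\lambda)$ vary in a small closed disc centered at $(\bar\nu,\bar\lambda)$; all estimates are uniform on it. Put
\[
\rho=\frac\nu\mu,\qquad \omega_*=\omega_0+\frac{\tau\lambda\mu}{\omega_0s_0^2}.
\]
Let $U_\rho$ be $\Theta(r-\rho)$ for $r\ge2$, joined by a cut-off to the constant $s_0$ for $r\le1$. Then $\|\Delta U_\rho-V'(U_\rho)\|_\infty=O(\mu)$. Fix $\eta\in C_0^\infty(\R)$ with $\int\eta\,\Theta'=1$. We work in the space of continuous radial functions vanishing at infinity.

First, for every $f$ in this space the problem
\[
-\Delta w+V''(U_\rho)w=f+\beta\,\eta(r-\rho),\qquad w(\rho)=0,
\]
has a unique solution $(w,\beta)$, and $\|w\|_{W^{1,\infty}}+|\beta|\le C\|f\|_\infty$. The problem is Fredholm of index zero, so it is enough to bound $\|w\|_\infty+|\beta|$. Suppose that $\rho\to\infty$, $\|f\|_\infty\to0$ and $\|w\|_\infty+|\beta|=1$. A subsequence of $w(\rho+\cdot)$ converges locally to a bounded solution of $-w''+V''(\Theta)w=\beta\eta$ with $w(0)=0$. Multiplying by $\Theta'$ we see that the limit of $\beta$ is $0$, and then so is that of $w$. Outside a layer $|r-\rho|\le C$ we have $V''(U_\rho)\ge c$, so the maximum principle gives $\|w\|_\infty\to0$, a contradiction.

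Next, given a bounded $U$, let $\Phi$ be the bounded solution of $(-\Delta+\mu^2+q^2U^2)\Phi=q\omega_*U^2$, and put $g=\Omega^2-\omega_0^2$. The inverse of this operator has norm at most $\mu^{-2}$ in $L^\infty$. So on bounded sets $q\Phi$ and $g$ are $O(\mu)$, and they are Lipschitz functions of $U$ with constant $O(\mu)$. The contraction principle gives $U=U_\rho+w$ and $\beta$, continuous in $(\nu,\lambda)$, such that
\begin{equation}\label{proj}
-\Delta U+V'(U)-gU=\beta\,\eta(r-\rho),\qquad \|w\|_{W^{1,\infty}}+|\beta|=O(\mu).
\end{equation}
Comparison with an exponential for $r\ge\rho+C$ completes the proof of \eqref{Uest}.

Write $q\Phi(y)=\frac{\tau\mu}{\omega_0s_0^2}\varphi(\mu y)$. Then $-\Delta\varphi+\varphi\to\bar\Gamma\,\mathbf 1_{B_\nu}$ in $L^2(\R^2)$. So $\varphi$ converges uniformly to a function $\varphi_\nu$ which equals $\bar\Gamma\big(1-\nu\rK_1(\nu)\rI_0(|\cdot|)\big)$ in the disc $B_\nu$. We have
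\[
\varphi_\nu|_{\de B_\nu}=\bar\Gamma\nu\,\rI_1(\nu)\rK_0(\nu),\qquad \int_{B_\nu}\varphi_\nu=\bar\Gamma\pi\nu^2(1-2p_1),\qquad g=\frac{2\tau\mu}{s_0^2}\big(\lambda-\varphi_\nu(\mu y)+o(1)\big).
\]
Multiply \eqref{proj} by $U_\rho'$ and integrate in $dr$. After an integration by parts the terms containing $w$ are $O(\mu^2)$. By \eqref{Fnu},
\[
\beta=-\frac\tau\rho+\tau\mu\big(\lambda-\varphi_\nu|_{\de B_\nu}\big)+o(\mu)=-\frac{\tau\mu}\nu\big(\de_\nu F+o(1)\big).
\]
Using the equation of $\Phi$ and \eqref{Uest} we also get
\begin{align*}
T&=\int\Big[\frac12|\nabla U|^2+V(U)-\frac12gU^2-\frac12q\Phi\,\Omega U^2\Big]\\
&=2\pi\rho\tau-\frac\tau\mu\int_{B_\nu}\Big(\lambda-\frac{\varphi_\nu}2\Big)+o\Big(\frac1\mu\Big)=\frac{2\pi\tau}\mu\big(F+o(1)\big).
\end{align*}
By Brouwer degree there are $(\nu,\lambda)\to(\bar\nu,\bar\lambda)$ for which $\beta=T=0$. Then $(U,\Phi)$ solves \eqref{tube} and decays exponentially with all its derivatives. At a negative minimum of $U$ we would have $|U|\le C\mu$ and $V'(U)/U-g>0$, which is impossible. So $U>0$, by the strong maximum principle.
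\end{proof}

\subsection{The second variation of the tube}

\begin{Lem}\label{le:T2}
For small $\mu$ in \eqref{regime}, the solution of Lemma \ref{le:tube} satisfies {\rm(T2)}.
\end{Lem}

\begin{proof}
Here $p_n$, $d_n$ and $\Lambda_n$ are evaluated at $\bar\nu$, and scalar products and norms are taken with respect to $r\,dr$. On functions with angular wave number $\pm n$, the operator $L(k/\rho)$ acts as $L_n(k)=S_n(k)+B_n(k)$, where
\begin{gather*}
S_n(k)=-\de_r^2-\frac1r\de_r+\frac{n^2}{r^2}+\frac{k^2}{\rho^2}+V''(U)-g,\qquad B_n(k)=4q^2\,\Omega U\,\cG_n(k)\,\Omega U\ge0,\\
\cG_n(k)=\Big(-\de_r^2-\frac1r\de_r+\frac{n^2}{r^2}+\frac{k^2}{\rho^2}+\mu^2+q^2U^2\Big)^{-1}.
\end{gather*}
Differentiating \eqref{tube} gives
\begin{equation}\label{exact}
L_1(0)U'=0,\qquad \Phi'=2q\,\cG_1(0)(\Omega UU').
\end{equation}
We decompose any $v$ as $v=tU'+w$ with $w(\rho)=0$.

\emph{Step 1: the component $w$.} We claim that
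\begin{equation}\label{gap}
\langle S_n(k)w,w\rangle\ge\langle S_0(0)w,w\rangle\ge c\|w\|_{H^1}^2,
\end{equation}
with $c$ independent of $\mu$. Otherwise there is a sequence with $\|w\|_{H^1}=1$ and $\limsup\langle S_0(0)w,w\rangle\le0$. The functions $\sqrt\rho\,w(\rho+\cdot)$ have a local weak limit $w_\infty\in H^1(\R)$ with $w_\infty(0)=0$. Since $V''(U)-g\ge c$ outside a layer $|r-\rho|\le C$, we get $w_\infty\ne0$ and $\int(w_\infty'^2+V''(\Theta)w_\infty^2)\le0$. So $w_\infty$ is a nonzero multiple of $\Theta'$, which contradicts $w_\infty(0)=0$.

\emph{Step 2: the component $U'$.} For $r\le1$ we have $\Delta U=O(\mu)$, hence $|U'|\le C\mu r$. Together with \eqref{Uest} this gives
\begin{equation}\label{loc}
\|U'\|_2^2=\rho\,(\tau+o(1)),\qquad \|U'/r\|_2^2=\frac{\tau+o(1)}\rho,\qquad |\langle U'/r^2,w\rangle|\le C\mu\|w\|_{H^1}.
\end{equation}
Fix $n$ and let $k$ be bounded. In the variable $x=r/\rho$, the measures $2\Omega UU'\,dr=\Omega\,d(U^2)$ have bounded total variation and exponentially small tails for $x>2$. They converge weakly to $-\omega_0s_0^2\delta_1$. Since $\rho^2q^2U^2=O(\mu)$, the kernel of $\cG_n(k)$ lies between two kernels $G_{n,s}(x,x')$ with $s=\bar\nu^2+k^2+o(1)$. The function $x'G_{n,s}(x,x')$ is bounded, and $xx'G_{n,s}(x,x')$ is continuous for $x,x'\ge0$ and $s>0$. Finally $q^2\rho^3\omega_0^2s_0^4\to\tau\bar\Gamma\bar\nu^3=\tau/d_1$. We obtain
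\begin{equation}\label{nonloc}
\langle B_n(k)U',U'\rangle=\frac\tau\rho\Big(\frac{p(n^2,\bar\nu^2+k^2)}{d_1}+o(1)\Big),\qquad \|B_n(k)U'\|_2\le Cq^2\rho\,\|U\|_2\le C\mu .
\end{equation}
Let $\vartheta\in\{0,1\}$. By \eqref{exact},
\[
\big(S_n(k)+\vartheta B_n(k)\big)U'=\Big(\frac{n^2-1}{r^2}+\frac{k^2}{\rho^2}\Big)U'+\vartheta B_n(k)U'-B_1(0)U' .
\]
So the terms coupling $tU'$ and $w$ are bounded by $C\mu|t|\,\|w\|_{H^1}$. As $\mu^2=o(1/\rho)$, from \eqref{gap}--\eqref{nonloc} we get
\begin{equation}\label{main}
\big\langle(S_n(k)+\vartheta B_n(k))v,v\big\rangle\ge\frac{\tau t^2}\rho\Big[n^2-1+k^2+\frac{\vartheta\,p(n^2,\bar\nu^2+k^2)-p_1}{d_1}+o(1)\Big]+c\|w\|_{H^1}^2 .
\end{equation}

Fix an integer $n_0$ with $n_0^2-1>p_1/d_1$. By \eqref{main} with $\vartheta=0$, the operators $S_{n_0}(0)$ and $S_0(n_0)$ are positive definite. By monotonicity $L_n(k)$ is positive definite, uniformly, when $n\ge n_0$ or $k\ge n_0$. For the remaining $(n,k)$ with $n\ne1$ the same follows from \eqref{main} with $\vartheta=1$ and Lemma \ref{le:bessel}.

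\emph{Step 3: the bending modes.} Let $n=1$, $0\le k\le n_0$ and $s=k^2/\rho^2$. Here the error in \eqref{main} is too large when $k$ is small, and we use (T1). The planar Pohozaev identity for \eqref{tube} reads $\int[W(U)-\frac12\Omega^2U^2-\frac12\mu^2\Phi^2]=0$. So $T=0$ means that $\|U'\|_2=\|\Phi'\|_2$. By \eqref{exact} and the resolvent identity,
\[
L_1(k)U'=s\big(U'-2q\Omega U\cG_1(k)\Phi'\big),
\]
and
\[
\langle L_1(k)U',U'\rangle=s\big(\|U'\|_2^2-\|\Phi'\|_2^2\big)+s^2\langle\cG_1(k)\Phi',\Phi'\rangle=s^2\langle\cG_1(k)\Phi',\Phi'\rangle .
\]
Since $\|\cG_1(k)\|\le\mu^{-2}$, $q=O(\mu^{3/2})$ and $\|\Phi'\|_2=O(\mu^{-1/2})$, the first formula gives $\|L_1(k)U'\|_2\le Cs/\mu$. The operator $\cG_1(k)$ decreases with $k$. So the second formula at $k=n_0$ and Step 2 give
\[
\langle\cG_1(k)\Phi',\Phi'\rangle\ge\frac{\rho^4}{n_0^4}\langle L_1(n_0)U',U'\rangle=\frac{\tau\rho^3}{n_0^4}\big(\Lambda_1(n_0)+o(1)\big)\ge c\mu^{-3}.
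\]
Together with \eqref{gap} this yields
\[
\langle L_1(k)v,v\rangle\ge\big(c\mu^{-3}-C\mu^{-2}\big)s^2t^2+c\|w\|_{H^1}^2 .
\]
Hence, for each fixed small $\mu$, $L_1(k)$ is bounded below by a positive multiple of $k^4$ for $0\le k\le n_0$, and the kernel of $L_1(0)$ is spanned by $U'$. This proves (T2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
By Theorem \ref{Th2} it is enough to show that a stable tube exists for all small $\mu$ and all $\Gamma\in\mathcal K$. If not, by compactness there is a sequence of parameters satisfying \eqref{regime} for which none exists. This contradicts Lemmas \ref{le:tube} and \ref{le:T2}.
\end{proof}

\section{The case $q=0$}

The following argument uses the sign structure of the first angular mode, which is familiar from the theory of Ginzburg-Landau vortices \cite{Mir}.

\begin{proof}[Proof of Proposition \ref{Prop3}]
We may assume $\ell>0$. Let $\psi=ue^{i\ell\theta}$ be the profile of the vortex. It is a critical point of $J_0(\psi)=\int[\frac12|\nabla\psi|^2+W(|\psi|)-\frac12\omega^2|\psi|^2]$. For $\xi=e^{i\ell\theta}(a\cos\theta+ib\sin\theta)$, with $a,b$ real functions of $(r,x_3)$, the second variation of $J_0$ is
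\[
\frac12\int\Big[|\nabla a|^2+|\nabla b|^2+\frac{(\ell-1)^2(a^2+b^2)+2\ell(a+b)^2}{r^2}+\big(W''(u)-\omega^2\big)a^2+\Big(\frac{W'(u)}u-\omega^2\Big)b^2\Big].
\]
It vanishes for $\xi=\de_1\psi$, that is for $a=\de_ru$ and $b=-\ell u/r<0$. Replace $a$ with $|a|$. Only the term $(a+b)^2$ changes, and it decreases strictly on the set $\{\de_ru<0\}$, which is not empty because $u$ decays. We obtain $\xi\in H^1$ with $J_0''(\psi)[\xi,\xi]<0$ and $\int\psi\bar\xi=0$.

Consider the state with field $\psi+\eps\xi$ and time derivative $-i\omega_\eps(\psi+\eps\xi)$, where $\omega_\eps=\omega+O(\eps^2)$ is chosen to keep the charge fixed. On this state $\cE-\omega\cC=J_0(\psi+\eps\xi)+O(\eps^4)$, which is less than $J_0(\psi)$ for small $\eps\ne0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBBS} J. Bellazzini, V. Benci, C. Bonanno, E. Sinibaldi, \emph{On the existence of hylomorphic vortices in the nonlinear Klein-Gordon equation}, arXiv:1211.5553.

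\bibitem{BF09} V. Benci, D. Fortunato, \emph{Three-dimensional vortices in Abelian gauge theories}, Nonlinear Anal. \textbf{70} (2009), 4402--4421.

\bibitem{BF10} V. Benci, D. Fortunato, \emph{Spinning Q-balls for the Klein-Gordon-Maxwell equations}, Commun. Math. Phys. \textbf{295} (2010), 639--668.

\bibitem{BF12} V. Benci, D. Fortunato, \emph{Hylomorphic solitons and charged Q-balls: existence and stability}, arXiv:1212.3236.

\bibitem{BMP} L. Bronsard, B. Merlet, M. Pegon, \emph{Symmetry breaking in the liquid drop model with screened interactions}, arXiv:2510.11893.

\bibitem{Ch} Q. Chen, \emph{Hydrodynamic and Rayleigh-Plateau instabilities of Q-strings}, arXiv:2412.09815.

\bibitem{C} S. Coleman, \emph{Q-balls}, Nucl. Phys. B \textbf{262} (1985), 263--283.

\bibitem{CM} S. Cuccagna, M. Maeda, \emph{On orbital instability of spectrally stable vortices of the NLS in the plane}, arXiv:1508.03146.

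\bibitem{DMP} P. d'Avenia, J. Mederski, A. Pomponio, \emph{Vortex ground states for Klein-Gordon-Maxwell-Proca type systems}, J. Math. Phys. \textbf{58} (2017), 041503.

\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry, I}, J. Funct. Anal. \textbf{74} (1987), 160--197.

\bibitem{Mir} P. Mironescu, \emph{On the stability of radial solutions of the Ginzburg-Landau equation}, J. Funct. Anal. \textbf{130} (1995), 334--344.

\bibitem{Miz} T. Mizumachi, \emph{Instability of vortex solitons for 2D focusing NLS}, arXiv:math/0605032.

\bibitem{DLMF} F.W.J. Olver, D.W. Lozier, R.F. Boisvert, C.W. Clark (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{PW} R.L. Pego, H.A. Warchall, \emph{Spectrally stable encapsulated vortices for nonlinear Schr\"odinger equations}, J. Nonlinear Sci. \textbf{12} (2002), 347--394.

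\bibitem{RV} E. Radu, M.S. Volkov, \emph{Stationary ring solitons in field theory -- knots and vortons}, Phys. Rep. \textbf{468} (2008), 101--151.

\bibitem{RW} X. Ren, J. Wei, \emph{A toroidal tube solution to a problem involving mean curvature and Newtonian potential}, Interfaces Free Bound. \textbf{13} (2011), 127--154.

\bibitem{VW} M.S. Volkov, E. W\"ohnert, \emph{Spinning Q-balls}, Phys. Rev. D \textbf{66} (2002), 085003.

\end{thebibliography}
\end{document}
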